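\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\nc}{\newcommand}
\nc{\fg}{\mathfrak g}\nc{\fa}{\mathfrak a}\nc{\fh}{\mathfrak h}
\nc{\fgl}{\mathfrak{gl}}\nc{\fsl}{\mathfrak{sl}}\nc{\osp}{\mathfrak{osp}}
\nc{\C}{\mathbb C}\nc{\Z}{\mathbb Z}
\nc{\KL}{\mathrm{KL}_\kappa}\nc{\cU}{\mathcal U_\zeta}
\nc{\cP}{\mathcal P}\nc{\cN}{\mathcal N}\nc{\cI}{\mathcal I}
\nc{\cS}{\mathcal S}\nc{\OS}{\mathcal{OS}}
\nc{\bV}{\mathbf V}\nc{\bW}{\mathbf W}\nc{\bK}{\mathbf K}
\nc{\bP}{\mathbf P}\nc{\sP}{\mathsf P}\nc{\one}{\mathbf 1}
\nc{\St}{\mathrm{St}}\nc{\ol}{\overline}\nc{\wh}{\widehat}
\nc{\Hom}{\operatorname{Hom}}\nc{\End}{\operatorname{End}}
\nc{\Ind}{\operatorname{Ind}}\nc{\im}{\operatorname{Im}}
\nc{\ch}{\operatorname{ch}}\nc{\str}{\operatorname{str}}
\nc{\sgn}{\operatorname{sgn}}
\newenvironment{thm}[1]{\label{#1}{\bf Theorem.\ }\em}{\par}
\newenvironment{prop}[1]{\label{#1}{\bf Proposition.\ }\em}{\par}
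\newenvironment{lem}[1]{\label{#1}{\bf Lemma.\ }\em}{\par}
\newenvironment{cor}[1]{\label{#1}{\bf Corollary.\ }\em}{\par}

\begin{document}

\title[Kazhdan--Lusztig equivalence for $\fgl(n|1)$]
{The Kazhdan--Lusztig tensor equivalence for $\fgl(n|1)$ at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kazhdan--Lusztig category of affine $\fgl(n|1)$ at a negative
rational shifted level $\kappa$ with numerator at least $n+2$ in absolute value is
braided tensor equivalent to the category of finite-dimensional modules over the
quantum supergroup at the root of unity $\exp(\pi i/\kappa)$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\fg=\fgl(n|1)$, $n\geq 2$, and let $\wh\fg$ be the affinization of $\fg$ with
respect to the form $\kappa\str(xy)-\frac12\mathrm{Killing}(x,y)$, so that $\kappa=0$
is the critical level. Denote by $\KL$ the category of finitely generated
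$\wh\fg$-modules which have integral weights, finite-dimensional conformal weight
spaces and conformal weights bounded from below. Put $\zeta=\exp(\pi i/\kappa)$ and
denote by $\cU$ the category of finite-dimensional modules with integral weights over
the divided power form of $U_\zeta(\fg)$.

For a simple Lie algebra at negative level, Kazhdan and Lusztig~\cite{KL} constructed
a braided tensor equivalence between the analogous categories. An equivalence for
$\fgl(m|n)$ was predicted, in terms of derived categories, in~\cite{BFGT}; see
also~\cite{CLR}. We prove this prediction for $\fgl(n|1)$ and
\begin{equation}\label{level}
\kappa=-e/f,\qquad e,f\in\Z_{>0},\quad \gcd(e,f)=1,\quad e\geq n+2.
\end{equation}
In this case $\zeta^2$ has order $e$. We show that the objects of $\KL$ have finite
length (Proposition~\ref{finlen}), so that the fusion product is defined, and that
{\em $\KL$ and $\cU$ are equivalent as abelian braided monoidal categories}
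(Theorem~\ref{main}). In particular, $\KL$ is rigid and has enough projectives
(Corollary~\ref{rigidall}). We do not treat the numerators $e\leq n+1$, nor
$\fgl(m|n)$ with $m,n\geq2$, where the two simple factors of the even part have
shifted levels of opposite signs.

Tensor equivalences of this kind are known for $\fgl(1|1)$ and for related
superalgebras with abelian even part, see~\cite{CMY1},\cite{CLR},\cite{CN}. The case
of $\osp(1|2n)$ at irrational level, where the category is semisimple, is studied
in~\cite{CMY2}. In~\cite{CL} a partial semisimplification of quantum $\fsl(2|1)$ at a
root of unity is related to weight modules over affine $\fsl_2$ at admissible level.
A geometric approach to quantum supergroups at roots of unity is developed
in~\cite{TY}. In our setting nothing is semisimplified, and both the odd and the even
roots contribute to extensions.

Both categories receive a functor from the oriented skein category. We single out an
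object $\sP$ of the skein category whose two images are simple and projective. On the
quantum side we prove a Schur--Weyl duality for the tensor ideal generated by $\sP$
(Corollary~\ref{full}). This determines the rank of a pairing defined in the skein
category itself, and a dimension count transfers the duality to the affine side.

The use of Hecke algebras and tangles to compare braided categories goes back
to~\cite{KW}; for affine $\fsl_2$ see~\cite{MY}. The natural module and the Steinberg
module play the same roles as in~\cite{KL}. Tensor products of a typical Kac module
with powers of the natural module were used for $\fgl(m|n)$ in~\cite{BS}, and the
splitting of morphisms in~\ref{enough} is borrowed from~\cite{BEO}. The proof of
finite length uses the chain of odd reflections described in~\cite{GS}.

\section{Preliminaries}
The ground field is $\C$, and~(\ref{level}) is assumed throughout. We put $N:=n-1$.

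\subsection{Roots and Kac modules}\label{roots}
Write $\fg=\fgl(V)$, where $V$ has a basis $v_0,\dots,v_n$ in which $v_0$ is odd and
the other vectors are even. The weights $\varepsilon_i$ of these vectors are
orthogonal, $(\varepsilon_0,\varepsilon_0)=-1$ and $(\varepsilon_i,\varepsilon_i)=1$
for $i\geq1$. The positive roots are $\varepsilon_i-\varepsilon_j$, $i<j$. One has
$\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$, where $\fg_0=\fgl_1\oplus\fgl_n$ and the roots
of $\fg_1$ are $\beta_i:=\varepsilon_0-\varepsilon_i$. We take the Weyl vector $\rho$
with $(\rho,\varepsilon_0)=-1$ and $(\rho,\varepsilon_i)=-i$ for $i\geq 1$.

We say that a module has {\em integral weights} if it is a sum of weight spaces of
weights $\mu=\sum\mu_i\varepsilon_i$, $\mu_i\in\Z$, and the weight space $\mu$ has
parity $\mu_0$ modulo $2$. For a dominant $\mu$ let $L_0(\mu)$ be the simple
$\fg_0$-module of highest weight $\mu$ and
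$K(\mu):=\Ind_{\fg_0+\fg_1}^{\fg}L_0(\mu)$ the Kac module.

For a partition $\nu$ the module $S_\nu V$ is simple or zero, see~\cite{BR}. The
Casimir element acts on it by $|\nu|N+2c(\nu)$, where $c(\nu)$ is the sum of the
contents of the boxes. We fix the partition $\lambda$ with $n$ parts and the weight
$\sigma$ given by
$$\lambda_i:=(e-1)(n-i)+1,\qquad
\sigma:=n\varepsilon_0+(e-1)\sum_{i=1}^n(n-i)\varepsilon_i,$$
and put $r:=|\lambda|$. Then $P:=S_\lambda V$ has highest weight $\sigma$, and
\begin{equation}\label{typical}
(\sigma+\rho,\beta_i)=-1-e(n-i),\qquad (n\varepsilon_0+\rho,\beta_i)=i-1-n.
\end{equation}
Thus $P\cong K(\sigma)$ and $\Lambda^nV\cong K(n\varepsilon_0)$ are typical. In
particular, $P$ is projective and injective among finite-dimensional modules with
integral weights.

For a word $w$ in the letters $\uparrow,\downarrow$ let $V_w$ be the corresponding
tensor product of copies of $V$ and $V^*$. We set
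$$m_w:=[P\otimes V_w:P].$$

\subsection{The affine superalgebra}\label{affine}
Since $N\neq0$, the universal vertex superalgebra $\one$ of $\wh\fg$ is the tensor
product of the universal affine vertex superalgebra of $\fsl(n|1)$ of level $\kappa-N$
and a non-degenerate Heisenberg algebra. The latter contributes only a Fock factor to
a highest weight module, so results on such modules over $\fsl(n|1)^{(1)}$ apply to
$\wh\fg$. By~\cite{GK}, the vacuum module over $\fsl(n|1)^{(1)}$ is simple unless
$\kappa\in\mathbb Q_{\geq0}$. Hence $\one$ is simple.

By a $\wh\fg$-module we mean a grading-restricted generalized module over $\one$,
unless it is a Verma module or a subquotient of one. Put
$$\fg_{<0}:=t^{-1}\fg[t^{-1}],\qquad \ol M:=M/\fg_{<0}M.$$
The module $M$ is finitely generated (equivalently, $C_1$-cofinite) if and only if
$\dim\ol M<\infty$. The objects of $\KL$ are such modules with integral weights. By
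the Sugawara formula, $2\kappa L_0$ acts on $\ol M$ as the Casimir element of $\fg$.

For a finite-dimensional $\fg$-module $Z$ let $\wh Z$ be the Weyl module induced from
$Z$. A finitely generated module $M$ has a filtration by Weyl modules, a {\em Weyl
flag}, if and only if it is free over $U(\fg_{<0})$. The factors can then be taken to
be $\wh Z$, where $Z$ runs through the composition factors of $\ol M$. Direct summands
of such $M$ also have Weyl flags.

\subsection{The quantum supergroup}\label{quantum}
Let $U$ be the specialization at $\zeta$ of the divided power form of $U_q(\fg)$, and
let $U_0$, $U_\pm$ be its Hopf subalgebras corresponding to $\fg_0$,
$\fg_0+\fg_{\pm1}$. Multiplication identifies $U$ with
$\Lambda_-\otimes U_0\otimes\Lambda_+$ and with
$\Lambda_+\otimes U_0\otimes\Lambda_-$, where $\Lambda_+$ and $\Lambda_-$ are quantum
exterior algebras on the odd root vectors $E_1,\dots,E_n$ and $F_1,\dots,F_n$,
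see~\cite{ZR},\cite{ZC}. By~\cite{ZR}, on a highest weight vector of weight $\mu$
\begin{equation}\label{zhang}
E_1\cdots E_nF_1\cdots F_n\ \text{ acts as a unit times }\
\prod_{i=1}^n[(\mu+\rho,\beta_i)]_\zeta.
\end{equation}

The category $\cU$ is rigid, and the universal $R$-matrix~\cite{KT} makes it braided.
Let $\bV$ be the natural module. The braiding $T$ of $\bV\otimes\bV$ is given by
\begin{equation}\label{R}
\begin{gathered}
T(v_0\otimes v_0)=-\zeta^{-1}v_0\otimes v_0,\qquad
T(v_b\otimes v_b)=\zeta\, v_b\otimes v_b,\\
T(v_a\otimes v_b)=v_b\otimes v_a,\qquad
T(v_b\otimes v_a)=v_a\otimes v_b+(\zeta-\zeta^{-1})v_b\otimes v_a,
\end{gathered}
\end{equation}
where $0\leq a<b\leq n$. Note that this matrix is symmetric.

\subsection{Hecke algebras and the skein category}\label{skein}
Let $H_d$ be the Hecke algebra of $S_d$, with $(T_i-\zeta)(T_i+\zeta^{-1})=0$. For
$d<e$ it contains the antisymmetrizing idempotent $y_d$, on which each $T_i$ acts by
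$-\zeta^{-1}$.

The hook lengths in the first column of $\lambda$ are $1,1+e,\dots,1+(n-1)e$, so
$\lambda$ is an $e$-core. Hence no other partition has the same multiset of contents
modulo $e$, and the corresponding block $b_\lambda H_r$ is a matrix algebra whose size
is the number $f_\lambda$ of standard $\lambda$-tableaux, see~\cite{DJ}. Since
$\lambda$ has $n$ rows, $b_\lambda y_n\neq0$. We fix a primitive idempotent
$$\pi_\lambda\in y_nb_\lambda H_ry_n.$$

Let $\OS$ be the additive Karoubian envelope of the category of linear combinations of
framed oriented tangles modulo the following relations: the crossing satisfies the
quadratic relation above, the curl equals $\zeta^N$, and the circle equals
$[N]_\zeta$. Its morphism spaces are finite-dimensional and
$\End(\uparrow^{\otimes d})=H_d$, see~\cite{Br}. An object of a ribbon category
satisfying these relations defines a braided monoidal functor from $\OS$. In
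particular, $\bV$ defines $F_q:\OS\to\cU$, see~\cite{QS}; we write $\bV_w:=F_q(w)$.

Let $\sP\in\OS$ be the image of $\pi_\lambda$. Then
\begin{equation}\label{brick}
\End(\sP)=\pi_\lambda H_r\pi_\lambda=\C.
\end{equation}

\section{The category $\KL$ at negative level}
In this section we construct a functor $\OS\to\KL$ and show that the image of $\sP$
is simple and projective.

\subsection{Finite length}
Let $\delta$ be the minimal positive imaginary root. For $l\in\Z$ consider the set of
simple roots
$$\Sigma_l:=\{\beta_1-l\delta,\ \varepsilon_1-\varepsilon_2,\dots,
\varepsilon_{n-1}-\varepsilon_n,\ (l+1)\delta-\beta_n\}.$$
The standard set is $\Sigma_0$. One passes from $\Sigma_l$ to $\Sigma_{l+1}$ by the
odd reflections in the roots $\gamma_{l,i}:=(l+1)\delta-\beta_i$, $i=n,\dots,1$. All
these sets define the same category $\mathcal O$. We label highest weight modules by
their $\rho$-shifted highest weights $\Lambda$, so $(\Lambda,\delta)=\kappa$. Under
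the odd reflection in $\gamma$, the label $\Lambda$ of a simple module becomes
$\Lambda+\gamma$ if $(\Lambda,\gamma)=0$ and does not change otherwise; see
\cite[Section~2]{GS}. The character of the Verma module with a given label is the same
for all $\Sigma_l$.

\subsubsection{}
\begin{prop}{finlen}
Verma modules and finitely generated $\wh\fg$-modules have finite length.
\end{prop}
\begin{proof}
A finitely generated module has a finite filtration by highest weight modules, so it
suffices to treat the Verma module with an arbitrary label $\Lambda$. Let $L$ be a
simple subquotient and let $\Lambda_l$ be its label with respect to $\Sigma_l$.

Follow the label of $L$ along the chain of odd reflections in the direction of
increasing $l$, and let $x_i$ be its scalar product with $\beta_i$. The reflection in
$\gamma_{l,i}$ changes the label only if $x_i=(l+1)\kappa$. In this case $x_i$ is
unchanged and the other $x_j$ increase by $1$. From then on
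$x_i\in(l+1)\kappa+\Z_{\geq0}$, and since $\kappa<0$ the index $i$ causes no further
change. Thus the label changes at most $n$ times. In particular, $\Lambda_l$ takes
constant values $\Lambda_{\pm}$ for $\pm l\gg0$.

Write $\Lambda-\Lambda_l=a_l\delta+b_l\beta_1+\eta_l$, where $\eta_l$ lies in the root
lattice of $\fsl_n$. By the above, $b_l$ is non-decreasing and $b_+-b_-\leq n$.
Comparing characters, we see that $L$ is a subquotient of the Verma module with label
$\Lambda$ for every $\Sigma_l$. Hence $\Lambda-\Lambda_l\in\Z_{\geq0}\Sigma_l$, which
gives
$$a_l+l\,b_l\geq0\quad\text{for all } l\in\Z.$$
Letting $l\to\pm\infty$ we get $b_-\leq0\leq b_+$. Therefore $|b_0|\leq n$; moreover
$a_0\geq0$.

The Casimir operator gives $(\Lambda_0,\Lambda_0)=(\Lambda,\Lambda)$, that is
$$(\xi,\xi)-2(\Lambda,\xi)+2|\kappa|a_0=0,\qquad \xi:=b_0\beta_1+\eta_0.$$
The form is positive definite on the root lattice of $\fsl_n$, so there are finitely
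many possibilities for $(a_0,b_0,\eta_0)$. Each simple subquotient has finite
multiplicity, since the weight spaces are finite-dimensional.
\end{proof}

\subsection{The fusion product}\label{fusion}
By Proposition~\ref{finlen}, the $C_1$-cofinite modules are exactly the modules of
finite length, so they are closed under taking contragredients. Under this condition
the category of $C_1$-cofinite modules carries the braided monoidal structure
of~\cite{HLZ}; see~\cite{CY} and, for superalgebras,~\cite{CMY1},\cite{CMOY}.

The product $M_1\boxtimes M_2$ is the target of a universal even intertwining operator
$\mathcal Y$, and it is right exact in each variable. The unit is $\one$, the twist is
$\theta=\exp(2\pi iL_0)$, and the braiding is determined by
\begin{equation}\label{braiding}
c\bigl(\mathcal Y(u,z)v\bigr)=(-1)^{|u||v|}\exp(zL_{-1})\,
\mathcal Y\bigl(v,\exp(\pi i)z\bigr)u.
\end{equation}
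The coefficients of $\mathcal Y$ span $M_1\boxtimes M_2$, so $\KL$ is closed under
$\boxtimes$.

The next lemma is proved as in~\cite{KL}.

\subsubsection{}
\begin{lem}{flag}
If $M_1,M_2\in\KL$ have Weyl flags, then so does $M_1\boxtimes M_2$, and the
$\fg$-modules $\ol{M_1\boxtimes M_2}$ and $\ol{M_1}\otimes\ol{M_2}$ have the same
composition factors. If $M_i=\wh Z_i$, then $u\otimes v\mapsto\mathcal Y(u,1)v$
induces an isomorphism $Z_1\otimes Z_2\to\ol{M_1\boxtimes M_2}$.
\end{lem}
\begin{proof}
Put $\Gamma:=\fg\otimes\C[t^{\pm1},(t-1)^{-1}]$ and place $M_1,M_2,M_3$ at the points
$1,0,\infty$. Since $\one$ is generated by the currents, morphisms from $M_3$ to the
contragredient module $(M_1\boxtimes M_2)'$ are the same as $\Gamma$-invariant forms
on $M_1\otimes M_2\otimes M_3$, see \cite[Chapter~9]{FB},\cite{ZL}.

Let $\fa\subset\Gamma$ consist of the functions vanishing at $\infty$. Filter
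$M:=M_1\otimes M_2$ by conformal weight and $\fa$ by the order of the poles. By
partial fractions, the associated graded of $\fa$ is $\fg_{<0}\oplus\fg_{<0}$, acting
on the two factors separately. Hence $M$ is a free $U(\fa)$-module, and $M/\fa M$ has
a $\fg$-stable filtration with associated graded $\ol{M_1}\otimes\ol{M_2}$. For Weyl
modules $M/\fa M=Z_1\otimes Z_2$.

Let $I^m\subset U(\fa)$ be spanned by the products whose total order of vanishing at
$\infty$ is at least $m$. The union $D$ of the finite-dimensional spaces
$D_m:=(M/I^mM)^*$ is a smooth module over the affine algebra at $\infty$, and the
invariant forms above are the morphisms $M_3\to D$. The spaces $D_m$ are
$L_0$-stable, and $D_1$ is the space of vectors killed by the positive modes. It
follows that $D$ is grading-restricted and that $D'$ is finitely generated. Therefore
$D'\cong M_1\boxtimes M_2$ and $\ol{M_1\boxtimes M_2}=M/\fa M$.

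Finally, $U(\fa)/I^m$ is the quotient of $U(\fg_{<0})$ by its part of degree at least
$m$, and $D_m^*$ is the corresponding quotient of $D'$. It is free over $U(\fa)/I^m$
for every $m$, so $D'$ is free over $U(\fg_{<0})$.
\end{proof}

\subsection{The natural module}
Set $X:=\wh V$ and $Y:=\wh{V^*}$. Both have only scalar endomorphisms, and $\theta$
acts on both by $\zeta^N$.

\subsubsection{}
\begin{prop}{rigid}
One has $(c_{X,X}-\zeta)(c_{X,X}+\zeta^{-1})=0$, and $X$ is rigid with dual $Y$.
\end{prop}
\begin{proof}
Decompose $X\boxtimes X$ and $X\boxtimes Y$ into generalized eigenspaces of $\theta$.
The eigenvalues are $\zeta^{2N\pm2}$ in the first case and $1,\zeta^{2N}$ in the
second. They are distinct by~(\ref{level}), so Lemma~\ref{flag} gives
$$X\boxtimes X\cong\wh{S^2V}\oplus\wh{\Lambda^2V},\qquad
X\boxtimes Y\cong\one\oplus\wh{\fsl(V)}.$$
The image of $\mathcal Y(u,z)v$ in $\ol{X\boxtimes X}=V\otimes V$ is
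$z^{s/\kappa}(u\otimes v)$, where $s$ is the super flip. By~(\ref{braiding}),
$c_{X,X}$ acts on $V\otimes V$ as $\zeta^{s}s$. This proves the quadratic relation.

Let $\iota:\one\to X\boxtimes Y$ be the inclusion and
$\mathrm{ev}:Y\boxtimes X\to\one$ the projection, and put
$g:=1_X\boxtimes\mathrm{ev}\neq0$. Suppose that $g\circ(\iota\boxtimes1_X)=0$. The
double braiding $c_{Y,X}c_{X,Y}=\zeta^{-2N}\theta$ is the identity on
$\wh{\fsl(V)}$, so
$$g\circ(c_{Y,X}\boxtimes1)\circ(c_{X,Y}\boxtimes1)=g.$$
On the other hand, naturality of the double braiding of $X$ with $Y\boxtimes X$ gives
$$g\circ(c_{Y,X}\boxtimes1)\circ(1\boxtimes c_{X,X}^2)\circ(c_{X,Y}\boxtimes1)=g.$$
Since $c_{X,X}^2-1$ is invertible, we obtain $g=0$, a contradiction.

Thus we may rescale $\iota$ so that $g\circ(\iota\boxtimes1_X)=1_X$. The scalar
$h:=(\mathrm{ev}\boxtimes1_Y)(1_Y\boxtimes\iota)$ then satisfies
$\mathrm{ev}\circ(h\boxtimes1_X)=\mathrm{ev}$, so $h=1$.
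\end{proof}

\subsubsection{}
The products of copies of $X$ and $Y$ therefore form a ribbon category. The crossing
and the curl satisfy the relations of~\ref{skein}, and these force the value of the
circle, because $\zeta^2\neq1$. We obtain a braided monoidal functor
$$F_\kappa:\OS\to\KL,\qquad F_\kappa(\uparrow)=X.$$
We write $X_w:=F_\kappa(w)$.

\subsubsection{}
\begin{lem}{imageP}
One has $F_\kappa(\sP)\cong\wh P$.
\end{lem}
\begin{proof}
Let $J_k\in H_d$ be the Jucys--Murphy element, that is the double braiding of the
first $k-1$ strands with the $k$th one. It acts on $X^{\boxtimes k}$ as
$\zeta^{-N}\theta\circ(\theta^{-1}\boxtimes1)$. For $\mathbf i\in(\Z/e)^d$ let
$X(\mathbf i)$ be the summand of $X^{\boxtimes d}$ on which each $J_k$ has the
generalized eigenvalue $\zeta^{2i_k}$. On a composition factor $S_\nu V$ of $\ol M$
the twist has the eigenvalue $\zeta^{|\nu|N+2c(\nu)}$. Hence Lemma~\ref{flag}, the
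Pieri rule and induction on $d$ give
$$[\ol{X(\mathbf i)}]=\sum_{\mathsf t}[S_{\mathrm{shape}(\mathsf t)}V],$$
where $\mathsf t$ runs through the standard tableaux with content sequence $\mathbf i$
modulo $e$. Take $d=r$ and sum over all orderings $\mathbf i$ of the contents of
$\lambda$ modulo $e$. We get $[\ol{b_\lambda X^{\boxtimes r}}]=f_\lambda[P]$. Since
$b_\lambda X^{\boxtimes r}\cong F_\kappa(\sP)^{\oplus f_\lambda}$ has a Weyl flag, the
assertion follows.
\end{proof}

\subsection{The Steinberg module}\label{KK}
We use the Kac--Kazhdan formula for superalgebras, see~\cite{G},\cite{GK}. Up to a
non-zero constant, the Shapovalov determinant on a weight space of the Verma module
with label $\Lambda$ is a product of factors of three kinds: $(\Lambda,\delta)$;
$(\Lambda,\gamma)$ for a positive odd root $\gamma$; and $(\Lambda,\gamma)-m$ for a
positive even real root $\gamma$ and $m\in\Z_{>0}$. The exponent of the last factor is
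the dimension of the same weight space in the Verma module with label
$\Lambda-m\gamma$. Since $\kappa\neq0$, the label of any composition factor is
obtained from $\Lambda$ by a sequence of steps $\Lambda\mapsto\Lambda-\gamma$,
$\Lambda\mapsto\Lambda-m\gamma$, at each of which the corresponding factor of the
second or third kind vanishes.

\subsubsection{}
\begin{prop}{affSt}
The module $\wh P$ is simple, projective and injective in $\KL$, and
$[\wh P\boxtimes X_w:\wh P]=m_w$ for every word $w$.
\end{prop}
\begin{proof}
Let $\cS$ be the set of integral weights $\mu$ of $\fg$ such that
$(\mu+\rho,\beta_i)\equiv-1$ modulo $e$ for all $i$. It contains $\sigma$ and is
stable under the dot action of $S_n$. For $\mu\in\cS$ one has
$(\mu+\rho,\alpha)\in e\Z$ for all even roots $\alpha$ of $\fg$. Note that
$j\kappa\in\Z$ implies $j\kappa\in e\Z$ for $j\in\Z$. Hence no odd step in~\ref{KK}
starts or ends in $\cS$, and an even step with one end in $\cS$ has $m\in e\Z$, so its
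other end lies in $\cS$ too.

Let us show that $\wh{K(\mu)}$ is simple for dominant $\mu\in\cS$. Replace $\kappa$ by
$\kappa+\epsilon$. For a $\fg_0$-module $Z$ in the category $\mathcal O$ let
$I(Z)\to I^\vee(Z)$ be the canonical map from the module induced from
$\fg_0+\fg_1+t\fg[t]$ to the module coinduced from the opposite parabolic subalgebra;
we place $Z$ in degree $0$. Let $v(Z)$ be the formal character whose coefficients are
the orders of vanishing at $\epsilon=0$ of the determinants of this map on the weight
spaces. It is additive in $Z$, since $I$ and $I^\vee$ are exact.

If $Z$ is a Verma module, the Shapovalov map of $I(Z)$ is the composition of the
canonical map with $I^\vee$ applied to the Shapovalov map of $Z$. Thus the determinant
of the canonical map, as a polynomial in the highest weight and the level, is the
Kac--Kazhdan determinant with the factors of the roots of $\fg_0$ omitted. For a
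highest weight $\nu\in\cS$ the factors which vanish at $\epsilon=0$ are
$(\nu+\rho,\alpha)+j(\kappa+\epsilon)-m$, where $\alpha$ is even, $j>0$ and
$m=(\nu+\rho,\alpha)+j\kappa\in\Z_{>0}$. Their zeros are simple.

Put $\chi(\nu):=\sum_{u\in S_n}\sgn(u)\ch M(u\cdot\nu)$, where $M(\nu)$ is the Verma
module over $\wh\fg$ with highest weight $\nu$, and write
$(\mu+\rho,\alpha)=ep_\alpha$. The Weyl character formula for $L_0(\mu)$ now gives
$$v(L_0(\mu))=\sum_{\alpha>0\text{ even}}\ \sum_{i=1}^{p_\alpha-1}
\exp\bigl(-ef\,i(p_\alpha-i)\delta\bigr)\,
\chi\bigl(\mu-e(p_\alpha-i)\alpha\bigr).$$
The substitution $i\mapsto p_\alpha-i$ acts on the argument of $\chi$ as the
reflection in $\alpha$, so it changes the sign of each term. Hence $v(L_0(\mu))=0$.
The canonical map is therefore injective at $\epsilon=0$, and $\wh{K(\mu)}$ is simple.

Consequently $\wh P=\wh{K(\sigma)}$ is simple and is not a composition factor of
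$\wh{K(\mu)}$ for $\mu\neq\sigma$. A non-split extension of two simple objects of
$\KL$, or its dual under the contragredient duality of category $\mathcal O$, is a
quotient of some $\wh{K(\mu)}$. So no such extension involves $\wh P$, and by
Proposition~\ref{finlen} the module $\wh P$ is projective and injective. Moreover, for
a simple $Z$ the multiplicity $[\wh Z:\wh P]$ is $1$ if $Z\cong P$ and $0$ otherwise.
The last assertion follows from Lemma~\ref{flag}.
\end{proof}

\section{Projective modules over the quantum supergroup}
In this section we show that $F_q$ is full on the tensor ideal generated by $\sP$ and
maps this ideal onto the projective objects of $\cU$.

\subsection{Typical modules}\label{qKac}
For a simple finite-dimensional $U_0$-module $Z$ of highest weight $\mu$ put
$\bK(Z):=\Ind_{U_+}^UZ$. Every non-zero submodule of $\bK(Z)$ contains the simple
$U_0$-module $F_1\cdots F_n\otimes Z$. By~(\ref{zhang}), $\bK(Z)$ is simple if none of
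the numbers $(\mu+\rho,\beta_i)$ is divisible by $e$. By~(\ref{typical}) this holds
for $\mu=n\varepsilon_0$ and $\mu=\sigma$.

The simple $U_0$-module $\St$ of highest weight $\sigma$ is a Steinberg module: it is
projective and has the same character as $L_0(\sigma)$, see~\cite{A}. The idempotents
$y_n$ and $\pi_\lambda$ lift to the Hecke algebras over $\C[[q-\zeta]]$, so their
images have the characters of $\Lambda^nV$ and $P$. Comparing characters, we obtain
$$\bK:=y_n\bV^{\otimes n}\cong\bK(\C_{n\varepsilon_0}),\qquad
\bP:=F_q(\sP)\cong\bK(\St),$$
and both modules are simple.

\subsubsection{}
\begin{lem}{qSt}
(i) The module $\bP$ is projective and injective.

(ii) One has $[\bP\otimes\bV_w:\bP]=m_w$.

(iii) Every simple object of $\cU$ is a quotient of some $\bP\otimes\bV_w$. Every
simple finite-dimensional $\fg$-module with integral weights is a subquotient of some
$P\otimes V_w$.
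\end{lem}
\begin{proof}
Put $\St':=F_1\cdots F_n\otimes\St$. The map $\Ind_{U_-}^U\St'\to\bP$ is surjective,
since $\bP$ is simple, and hence bijective by dimension. So
$\bP\cong\Ind_{U_0}^{U_+}\St'$ over $U_+$, and the tensor identity gives
$$\bP\otimes\bP\cong\Ind_{U_+}^U(\St\otimes\bP)\cong\Ind_{U_0}^U(\St\otimes\St').$$
This module is projective. Hence so is $\bP$, which is a direct summand of
$\bP\otimes\bP^*\otimes\bP$. In a rigid category projective objects are injective.
This proves (i).

By the tensor identity, $\bP\otimes\bV_w$ has a filtration by the modules $\bK(Z)$,
where $Z$ runs through the composition factors of the $U_0$-module $\St\otimes\bV_w$.
By (i), $\bP$ can occur in $\bK(Z)$ only as its head, that is only for $Z\cong\St$.
Therefore
$$[\bP\otimes\bV_w:\bP]=\dim\Hom_{U_0}(\St,\St\otimes\bV_w).$$
Both $U_0$-modules are tilting, so this dimension equals
$[L_0(\sigma)\otimes V_w:L_0(\sigma)]$. The same filtration for $\fg$ shows that the
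latter number is $m_w$. This proves (ii).

Every simple $U_0$-module with integral weights occurs in some $\St\otimes\bV_w$. Thus
every simple $L\in\cU$ is a subquotient of some $\bP\otimes\bV_w$, and likewise for
$\fg$. In particular, $L$ is a subquotient of some $\bV_{w'}$. The module
$\bP^*\otimes\bP\otimes L$ is a projective and injective subquotient of
$\bP^*\otimes\bP\otimes\bV_{w'}$, hence a direct summand, and it maps onto $L$. Since
$\bP^*$ is a summand of a tensor power of $\bV^*$, (iii) follows.
\end{proof}

\subsection{The commutant of $U_0$}
As a $U_0$-module, $\bV=\C v_0\oplus\bW$, where $\bW$ is the natural module for
quantum $\fgl_n$. For $0\leq m\leq d$ let $p_m\in\End_{U_0}(\bV^{\otimes d})$ be the
coordinate projection onto $v_0^{\otimes m}\otimes\bV^{\otimes(d-m)}$. The following
lemma is the place where the full strength of the bound $e\geq n+2$ is needed.

\subsubsection{}
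\begin{lem}{commutant}
One has $\End_{U_0}(\bV^{\otimes d})=\sum_{m\leq\min(n,d)}H_d\,p_mH_d$.
\end{lem}
\begin{proof}
We first prove the equality with $m$ ranging from $0$ to $d$. For
$I\subset\{1,\dots,d\}$ let $1_I$ be the coordinate projection onto the span of the
basis tensors having $v_0$ exactly in the positions $I$. Put $q_j:=1_{\{1,\dots,j\}}$.
For $|I|=j$ let $u_I$ be the shortest permutation taking $\{1,\dots,j\}$ to $I$.
By~(\ref{R}), $T_{u_I}$ maps the basis tensors in $\im q_j$ bijectively to those in
$\im 1_I$. The transpose of $T_{u_I}q_j$ is $q_jT_{u_I^{-1}}$, so
\begin{equation}\label{oneI}
1_I=T_{u_I}\,q_j\,T_{u_I^{-1}}.
\end{equation}

Write $\End_{U_0}(\bV^{\otimes d})=\bigoplus_jA_j$, where $A_j$ acts on the tensors
with $j$ factors $v_0$. By~\cite{DPS}, the map $H_k\to\End_{U_0}(\bW^{\otimes k})$ is
surjective for every $k$. Together with~(\ref{oneI}) this gives $A_j=H_dq_jH_d$. Since
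$p_j-q_j\in\bigoplus_{i>j}A_i$, descending induction on $j$ yields
$$\End_{U_0}(\bV^{\otimes d})=\sum_{m\leq d}H_d\,p_mH_d.$$

It remains to show that for $d>n$ the element $p_d$ lies in
$B:=\sum_{m<d}H_dp_mH_d$; tensoring with identity maps and using induction then gives
the lemma. Suppose that $p_d\notin B$. One has $T_ip_d=p_dT_i=-\zeta^{-1}p_d$, so
there is a functional $\phi$ on $\End_{U_0}(\bV^{\otimes d})$ such that
$$\phi(B)=0,\quad \phi(p_d)=1,\quad \phi(T_ix)=\phi(xT_i)=-\zeta^{-1}\phi(x).$$
The idempotent $y_{n+1}$ is defined, because $e>n+1$, and it kills
$\bW^{\otimes(n+1)}$. Applying it to the last $n+1$ factors, we get $\phi(q_{d-k})=0$
for $k>n$.

Put $z:=\zeta^{-2}$. By~(\ref{oneI}), $\phi(1_I)=z^{\ell(u_I)}\phi(q_{|I|})$. Summing
over $I\supset\{1,\dots,d-s\}$, we obtain
$$\phi(p_{d-s})=\sum_{k=0}^n\phi(q_{d-k})\binom{s}{k}_{\!z},\qquad
\binom{s}{k}_{\!z}=\prod_{i=1}^k\frac{1-z^{s-i+1}}{1-z^i},$$
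for $0\leq s\leq d$. The right-hand side is a polynomial in $z^s$ of degree at most
$n$. It vanishes at the $n+1$ distinct points $z,\dots,z^{n+1}$, so it is zero. For
$s=0$ this contradicts $\phi(p_d)=1$.
\end{proof}

\subsection{Schur--Weyl duality}
\subsubsection{}
\begin{prop}{SW}
The map $y_nH_{n+d}\,y_n\to\End_U(\bK\otimes\bV^{\otimes d})$ is surjective for
every $d$.
\end{prop}
\begin{proof}
The highest weight vector of $\bK$ is $v:=v_0^{\otimes n}$. Let
$\omega:\bK\to\C v$ be the projection onto its weight space; it is a homomorphism of
$U_-$-modules. Put $M:=\bV^{\otimes d}$ and define
$$\tau:\End_U(\bK\otimes M)\to\End_{U_0}(M),\qquad
v\otimes\tau(g)x=(\omega\otimes1)\,g(v\otimes x).$$
This is a homomorphism of $H_d$-bimodules.

The map $\tau$ is injective. Indeed, $\bK=U_-v$, so $v\otimes M$ generates
$\bK\otimes M$ over $U_-$. If $\tau(g)=0$, then $(\omega\otimes1)g=0$. Hence the image
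of the adjoint morphism $\bK\otimes M\otimes M^*\to\bK$ lies in the kernel of
$\omega$. Since $\bK$ is simple, $g=0$.

For $m\leq\min(n,d)$ let $h_m\in H_{n+d}$ be the braiding of the strands
$n-m+1,\dots,n$ with the strands $n+1,\dots,n+m$. By~(\ref{R}), this braiding takes
$v_0^{\otimes m}\otimes x$ to a non-zero multiple of $x\otimes v_0^{\otimes m}$ for
every basis tensor $x\in\bV^{\otimes m}$. Hence $\tau(y_nh_my_n)$ is a non-zero
multiple of $p_m$. By Lemma~\ref{commutant}, $\tau$ maps the image of $y_nH_{n+d}y_n$
onto $\End_{U_0}(M)$, and the assertion follows from the injectivity of $\tau$.
\end{proof}

\subsubsection{}
Let $\cI$ be the full subcategory of $\OS$ formed by the direct summands of finite
sums of the objects $\sP\otimes w$. It is a tensor ideal.

\begin{cor}{full}
The functor $F_q$ is full on $\cI$, and its essential image is the category of
projective objects of $\cU$.
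\end{cor}
\begin{proof}
Using the braiding and the duality, it suffices to consider morphisms
$\bP\otimes\bV^{\otimes d}\to\bP\otimes\bV^{\otimes d'}$. They vanish for $d\neq d'$,
since the two modules have no common weights. For $d=d'$ apply Proposition~\ref{SW}
and recall that $\pi_\lambda\in y_nH_ry_n$. Idempotents lift along surjections of
finite-dimensional algebras, so the image is closed under direct summands. The second
assertion now follows from Lemma~\ref{qSt}.
\end{proof}

\section{The equivalence}
\subsection{}
\begin{thm}{main}
Let $n\geq2$ and let $\kappa$ be as in~(\ref{level}). There is a $\C$-linear
equivalence of braided monoidal categories $\Phi:\cU\to\KL$ such that
$\Phi(\bV)\cong\wh V$.
\end{thm}

\subsection{Proof of Theorem~\ref{main}}
We first identify the two images of $\cI$.

\subsubsection{}
\begin{lem}{samekernel}
The functor $F_\kappa$ is full on $\cI$, and the restrictions of $F_\kappa$ and $F_q$
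to $\cI$ annihilate the same morphisms.
\end{lem}
\begin{proof}
By duality it suffices to consider the spaces $\Hom(\sP,\sP\otimes w)$.
By~(\ref{brick}), composition in $\OS$ defines a pairing
$$B_w:\Hom(\sP\otimes w,\sP)\times\Hom(\sP,\sP\otimes w)\to\C.$$
Let $F$ be one of the two functors. Since $F(\sP)\neq0$, the pairing $B_w$ is the
pull-back of the composition pairing between
$$\Hom(F(\sP\otimes w),F(\sP))\quad\text{and}\quad\Hom(F(\sP),F(\sP\otimes w)).$$
The object $F(\sP)$ is simple, projective and injective, and it has multiplicity $m_w$
in $F(\sP\otimes w)$, see~\ref{imageP}, \ref{affSt} and~\ref{qSt}. So both spaces have
dimension $m_w$, and the pairing between them is perfect.

For $F=F_q$, Corollary~\ref{full} shows that $B_w$ has rank $m_w$. Consequently
$F_\kappa$ also maps onto both spaces. For either functor the kernel on
$\Hom(\sP,\sP\otimes w)$ is then the radical of $B_w$.
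\end{proof}

\subsubsection{}
Let $\cP$ be the quotient of $\cI$ by this common kernel. It is a braided monoidal
category without unit, and we regard it as a full subcategory of both $\cU$ and $\KL$.
In $\cU$ it consists of all projective objects. In $\KL$ it is closed under direct
summands, and its objects are projective, because $\wh P$ is projective and $X_w$ is
rigid.

\subsubsection{}
\begin{lem}{enough}
Every simple object of $\KL$ is a quotient of an object of $\cP$.
\end{lem}
\begin{proof}
Call a simple object {\em covered} if it is such a quotient, and let $\cN$ consist of
the objects of $\KL$ with no covered composition factors. Since $\wh P$ is simple,
projective and injective, each of the following conditions is equivalent to $M\in\cN$:
\begin{enumerate}
\item $\Hom(Q,M)=0$ for all $Q\in\cP$;
\item $[M\boxtimes X_w:\wh P]=0$ for all $w$;
\item $\Hom(M,Q)=0$ for all $Q\in\cP$.
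\end{enumerate}
The module $\wh P$ is a summand of $X^{\boxtimes r}$. So it is rigid, and the functor
$\wh P\boxtimes-$ is exact and preserves $\cN$. This functor kills no non-zero object
$M$: the evaluation $\wh P^*\boxtimes\wh P\to\one$ is surjective, as $\one$ is simple,
so $\wh P^*\boxtimes\wh P\boxtimes M$ maps onto $M$.

By Lemmas~\ref{flag} and~\ref{qSt}~(iii), every simple object of $\KL$ is a
composition factor of some $Q\in\cP$. Thus it suffices to show that all composition
factors of $Q$ are covered.

Let $g:Q'\to Q$ be a morphism in $\cP$ and let $\im g$ be its image in $\KL$. The
number of covered composition factors of $\im g$ is
$\sum\dim\bigl(g\circ\Hom(Q'',Q')\bigr)$, where $Q''$ runs through the indecomposable
objects of $\cP$ up to isomorphism. This is also the length of the image of $g$ in
$\cU$. Furthermore, in $\cU$ the image and the cokernel of $g':=1_\bP\otimes g$ are
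projective, so $g'hg'=g'$ for some morphism $h$ in $\cP$. Therefore
$\wh P\boxtimes\im g$ is a direct summand of $\wh P\boxtimes Q$.

Choose morphisms $0=g_0,g_1,\dots,g_s=1_Q$ in $\cP$ whose images in $\cU$ form a
composition series of $Q$. Each $g_{i-1}$ factors through $g_i$, so the images in
$\KL$ form a filtration of $Q$. By the previous paragraph, $M:=\im g_i/\im g_{i-1}$
has exactly one covered composition factor, and $\wh P\boxtimes M\in\cP$. If $M$ were
not simple, it would have a non-zero submodule or quotient $M_1\in\cN$. Then
$\wh P\boxtimes M_1$ would be a non-zero submodule or quotient of $\wh P\boxtimes M$
lying in $\cN$, contrary to (3) or (1). Hence $M$ is simple and covered.
\end{proof}

\subsubsection{}
By Lemma~\ref{enough} and Proposition~\ref{finlen}, both $\cU$ and $\KL$ have enough
projectives, and in both cases the projective objects form the category $\cP$. So the
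identity functor of $\cP$ extends to an equivalence of abelian categories
$\Phi:\cU\to\KL$.

The bifunctors $\Phi(-)\boxtimes\Phi(-)$ and $\Phi(-\otimes-)$ are right exact in each
variable. Hence the isomorphism between them on $\cP\times\cP$ extends uniquely to
$\cU\times\cU$. Its compatibility with the associativity and the braiding consists of
equalities between natural transformations of right exact functors. They hold on
$\cP$, and therefore everywhere. An equivalence compatible with the products and their
associativity takes a unit object to a unit object, so $\Phi$ is braided monoidal.

Finally, $\Phi(\bV\otimes-)\cong X\boxtimes\Phi(-)$ on $\cP$, since both functors are
induced by $\uparrow\otimes\,-$, and hence on $\cU$. Evaluating at the unit, we get
$\Phi(\bV)\cong X=\wh V$. \qed

\subsection{}
\begin{cor}{rigidall}
For $\kappa$ as in~(\ref{level}) the category $\KL$ is rigid and the fusion product is
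exact. The category has enough projectives. They coincide with the injectives, have
Weyl flags, and are the direct summands of finite sums of the modules
$\wh P\boxtimes X_w$.
\end{cor}

\end{document}
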